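\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Avg}{\mathrm{A}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Pointwise convergence with many linear iterates]{Pointwise convergence of polynomial averages with arbitrarily many linear iterates, over the integers and the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
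Let $a_1,\dots,a_k$ be integers and let $P_1,\dots,P_l$ be integer polynomials of distinct degrees greater than $k$. We prove that in every probability-preserving system the averages
\[
\E_{n\in[N]}w(n)\prod_{i=1}^kf_i(T^{a_in}x)\prod_{j=1}^lg_j(T^{P_j(n)}x)
\]
of bounded functions converge almost everywhere, both for $w=1$ and for the von Mangoldt weight $w=\Lambda$. Here $k$ and $l$ are arbitrary and no mixing is assumed. The main tool is a power-saving bound for jumps that occur on sparse sets. It is proved by Cauchy--Schwarz and Shannon entropy, and it allows the arithmetic kernels that the circle method produces.
\end{abstract}

\maketitle

\section{Introduction}

We fix $k\ge1$, $l\ge0$, distinct nonzero integers $a_1,\dots,a_k$, and polynomials $P_1,\dots,P_l\in\Z[n]$ whose degrees satisfy
\begin{equation}\label{degrees}
k<d_1<\dots<d_l.
\end{equation}
A representative family of iterates is $n,2n,3n,4n,n^5,n^6$.

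A \emph{system} is a probability space $(X,\nu)$ with an invertible measure-preserving map $T$. For a weight $w$ and functions $f_i,g_j$ on $X$, put
\[
\Avg_{N,w}(x)=\E_{n\in[N]}w(n)\prod_{i=1}^kf_i(T^{a_in}x)\prod_{j=1}^lg_j(T^{P_j(n)}x).
\]

\subsection{Unweighted averages}

Multiple averages along integer polynomials converge in norm \cite{HK,Leibman,Walsh}. The Furstenberg--Bergelson--Leibman conjecture \cite{BL} predicts that they also converge almost everywhere. Since Bourgain's theorem for one polynomial \cite{B1}, progress has followed two separate lines.

The first uses the circle method. Krause, Mirek and Tao \cite{KMT} treated the pair $n,P(n)$, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated all families of \emph{distinct degrees}, even for commuting transformations. In these cases every function can be replaced by its major arc part.

The second concerns families in which \emph{all} iterates are linear, where no such replacement is possible. Bourgain \cite{B2} proved convergence for two functions. Recent preprints of OpenAI prove it for three functions on any system, and for any number of functions on a mixing system; see \cite{OAI} and the companion papers cited there.

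\subsection{Averages over the primes}

For $w=\Lambda$, norm convergence is due to Wooley and Ziegler \cite{WZ}; see also \cite{FHK}. Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT} proved pointwise convergence for the pair $n,P(n)$ with $\deg P\geq 2$. Mirek, Wan and Wright \cite{MWW} extended this to distinct degrees. Fornal and Krause \cite{FK} settled the case of two linear iterates, which \cite{KMTT} had recorded as open.

\subsection{Linear and nonlinear iterates together}

Our main result joins the two lines, for both weights. Say that a sequence $(b_t)$ has \emph{$J$ jumps of size $\eps$} if there are $u_1<v_1\le u_2<\dots\le u_J<v_J$ with $|b_{u_i}-b_{v_i}|>\eps$ for all $i$.

\begin{theorem}[Main theorem]\label{main}
Assume \eqref{degrees}, let $w=1$ or $w=\Lambda$, and let $(X,\nu,T)$ be any system.
\begin{itemize}
\item[(i)] If $f_i\in L^{p_i}(X)$ and $g_j\in L^{q_j}(X)$ with $\sum_i1/p_i+\sum_j1/q_j<1$, then $\Avg_{N,w}$ converges almost everywhere.
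\item[(ii)] If all the functions are bounded by $1$, then for $1\le\gamma<2$ and $0<\eps<1$ the sequence $(\Avg_{\lfloor\gamma2^t\rfloor,w}(x))_{t\ge0}$ has at most $C\eps^{-C}$ jumps of size $\eps$, outside a set of measure at most $\eps$. The constant $C$ depends only on the $a_i$ and the $P_j$.
\end{itemize}
\end{theorem}

Partial summation and the prime number theorem give the following.

\begin{corollary}
Assume \eqref{degrees}. For bounded functions, the averages
\[
\frac1{\pi(N)}\sum_{p\le N}\prod_{i=1}^kf_i(T^{a_ip}x)\prod_{j=1}^lg_j(T^{P_j(p)}x)
\]
over the primes converge almost everywhere.
\end{corollary}

For bounded functions and a single probability-preserving map, Theorem \ref{main} contains every pointwise convergence statement listed above. None of those results covers a family with $k\ge2$ and $l\ge1$. The purely linear case is proved here along the way and is not assumed. We do not prove the full conjecture; Section \ref{remarks} describes what is left.

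\subsection{Methods of proof}

Norm estimates bound the number of scales at which the averages jump on a dense set. They leave open the possibility that each of $1/\lambda$ scales has a jump on its own set of density $\lambda$. Theorem \ref{sparse} excludes this, with a power saving in $\lambda$. A chaining argument in the spirit of \cite{B1} then gives Theorem \ref{main}.

The core is Theorem \ref{linear}, which treats the linear iterates twisted by a kernel. We remove the functions one at a time by Cauchy--Schwarz, pairing a jump with a second jump at a much larger scale. This is a version of Walsh's reduction \cite{Walsh}. Because the second jump lies in a sparse set, its position must be chosen in a way that depends on the first. We record the choice in a \emph{selector} of small entropy that ignores one coordinate. The main new step, Lemma \ref{decouple}, shows that selectors can be resampled without losing this property. It uses the entropy argument known as pinning or correlation rounding \cite{RT}, arranged as in the Aldous--Hoover representation of exchangeable arrays \cite{Aldous}.

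The nonlinear iterates and the weight form the kernel. We reduce them to major arcs by the degree lowering method of Peluse and Prendiville \cite{PP,Peluse}. The closest earlier work on this step is \cite{BGS}, which treats the pattern $n,2n,n^3$. The Heath-Brown approximant and the use of $\ell^p$ improving are taken from \cite{KMTT,KMT}. The major arc kernels have unbounded period and depend on the base point, so a qualitative theorem for linear averages would not suffice for this argument.

\section{Notation}

We write $[N]=\{1,\dots,N\}$, $e(\theta)=e^{2\pi i\theta}$, and $\E$ for averages. Put $d_0=1$ and $d=d_l$. Constants $C,c>0$, and those implied by $\lesssim$ and $O(\cdot)$, may depend on the $a_i$ and $P_j$ and may change from line to line. After translating $g_j$ we assume $P_j(0)=0$.

Intervals are intervals of integers, and $I_t(x)$ is the dyadic interval of length $2^t$ containing $x$. The norm of $L^p(I)$ is normalized, and $I^*$ is a fixed large dilate of $I$. Gowers norms $U^s$ are normalized on the interval in question. We write $\Delta_hf(x)=f(x)\overline{f(x+h)}$, iterated when $h$ is a vector, and $\mathcal C$ for conjugation.

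The \emph{mean} of a periodic function is its average over a period. We often use the following fact.
\begin{equation}\label{periodic}
\parbox{0.86\textwidth}{Suppose $\Phi$ is a linear combination, with coefficients of total size at most $L_0$, of $1$-bounded functions on $\Z^r$ each having a period at most $L_0$. Then its average over a box with sides at least $L$ differs from its mean by $O_r(L_0^2/L)$.}
\end{equation}
The same holds for the polytope defining $U^s[L]$.

\section{High-level proof of the main theorem}

Fix $\gamma\in[1,2)$ and put $N_t=\lfloor\gamma2^t\rfloor$. Let $f_i,g_j$ be $1$-bounded functions on $\Z$, and set
\[
F(x,n)=\prod_{i=1}^kf_i(x+a_in),\qquad A_t(x)=\E_{n\in[N_t]}w(n)F(x,n)\prod_{j=1}^lg_j(x+P_j(n)).
\]
Then $|A_t|\lesssim1$. Fix $t_*\geq 1$ and a dyadic interval $I_0$ with $|I_0|\ge2^{2dt_*}$. All bounds are uniform in these choices.

A \emph{segment} is a triple $\s=(x,u,v)$ with $x\in I_0$ and $0\le u<v\le t_*$. It lies \emph{over} $x$, has \emph{endpoints} $u,v$, and \emph{contains} the scales $t\in[u,v]$. A nonnegative weight $\mu$ on segments is \emph{$(\lambda,m)$-sparse} if:
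\begin{itemize}
\item[(S1)] the segments over any one point have total weight at most $1$;
\item[(S2)] for each dyadic $I$ of length $2^t$, the segments over $I$ containing $t$ have total weight at most $\lambda|I|$;
\item[(S3)] there is a family $\mathcal J$ of dyadic intervals with $\sum_{J\in\mathcal J}|J|\le m|I_0|$ that contains $I_u(x)$ and $I_v(x)$ whenever $\mu(x,u,v)>0$.
\end{itemize}
We only consider segments of positive weight, and write $\mu_t(x)$ for the total weight of those over $x$ that have $t$ as an endpoint.

\begin{theorem}[Sparse jump estimate]\label{sparse}
For each $A\ge1$ there is $c>0$ such that, for $0<\lambda<1$ and every $(\lambda,\lambda^{-A})$-sparse weight,
\[
\sum_{\s=(x,u,v)}\mu(\s)|A_u(x)-A_v(x)|\lesssim_A\lambda^c|I_0|.
\]
\end{theorem}

This is proved in Section \ref{verify}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda_1$ be small and $\lambda_{s+1}=\lambda_s^2$. Write $A_J=A_t$ when $|J|=2^t$. Let $\mathcal S_0$ consist of the dyadic subintervals of $I_0$ of length $2^{t_*}$. Construct $\mathcal S_s\supset\mathcal S_{s-1}$ from large intervals to small ones. If $\hat J$ is the smallest member of $\mathcal S_s$ strictly containing a dyadic interval $J\notin\mathcal S_{s-1}$, we add $J$, and call it \emph{new}, when
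\[
\E_{x\in J}|A_J(x)-A_{\hat J}(x)|>\lambda_s.
\]
Put $B_s(x,t)=A_J(x)$, where $J$ is the smallest member of $\mathcal S_s$ containing $I_t(x)$. Then
\begin{equation}\label{stop}
\E_{x\in I}|A_t(x)-B_s(x,t)|\le\lambda_s\qquad(I\text{ dyadic},\ |I|=2^t).
\end{equation}
There are finitely many intervals, so $B_s(x,t)=A_t(x)$ for large $s$.

\emph{Counting stopping intervals.} Let $M_s=\lceil\lambda_s^{-C_1}\rceil$, and let $\Omega_s$ be the set of points lying in more than $2M_s$ members of $\mathcal S_s$, with $\Omega_0=\emptyset$. For each new $J$ in the first $2M_s$ generations of $\mathcal S_s$ and each $x\in J$, give weight $1/(2M_s)$ to the segment over $x$ joining the scales of $J$ and $\hat J$. This weight is $(1/M_s,2M_s)$-sparse. A point of $\Omega_s\setminus\Omega_{s-1}$ lies in at least $M_s$ such intervals. Theorem \ref{sparse} with $A=2$ gives
\[
\lambda_s|\Omega_s\setminus\Omega_{s-1}|\lesssim M_s^{-c}|I_0|.
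\]
For a suitable $C_1$, the set $\Omega=\bigcup_s\Omega_s$ therefore has size $O(\lambda_1|I_0|)$.

\emph{Comparing consecutive levels.} Put $D_s=B_{s+1}-B_s$ and $\eps_s=\lambda_s^{c_1}$, where $c_1\le1/2$ is chosen below. Let $E_s$ be the set of $x\notin\Omega$ with $\max_t|D_s(x,t)|>2\eps_s$.

For $x\in E_s$, let $u$ be the largest scale with $|D_s(x,u)|>2\eps_s$, and let $t'>u$ be the smallest scale with $|D_s(x,t')|\le\eps_s$. The difference $D_s$ vanishes on members of $\mathcal S_s$. Hence $t'$ exists and $B_s(x,\cdot)$ is constant on $[u,t']$. It follows that $I_u(x)$ and $I_{t'-1}(x)$ belong to $\mathcal S_{s+1}$. Let $I_v(x)$ be the smallest member of $\mathcal S_{s+1}$ containing $I_{t'}(x)$. Then $|A_u(x)-A_v(x)|>\eps_s$. Give $(x,u,v)$ weight $1$.

Condition (S1) is clear, and (S3) holds with $m=2M_{s+1}$. For (S2), suppose the segment over $x\in I$ contains $t$, where $|I|=2^t$. If $t<t'$ then $|D_s(x,t)|>\eps_s$. If $t\ge t'$ then $I_{t'-1}(x)$ is a maximal member of $\mathcal S_{s+1}$ strictly inside $I$, and $|D_s(x,t'-1)|>\eps_s$. These maximal members are disjoint. So \eqref{stop} and Markov's inequality give (S2) with $\lambda=4\lambda_s^{1/2}$. Theorem \ref{sparse} yields $\eps_s|E_s|\lesssim\lambda_s^{c}|I_0|$ with $c$ independent of $c_1$, and we take $c_1\le c/2$.

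\emph{Conclusion.} Outside a set of size $O(\lambda_1^{c_1}|I_0|)$ we have $\max_t|A_t-B_1(\cdot,t)|\lesssim\lambda_1^{c_1}$, and $B_1(x,\cdot)$ changes at most $2M_1$ times. Take $\lambda_1$ to be a small multiple of $\eps^{1/c_1}$. Apply this to the sequences $f_i(T^nx)$, $g_j(T^nx)$, integrate over $x$, and let $t_*\to\infty$. This proves (ii).

For bounded functions, (ii) gives almost everywhere convergence along $\lfloor\gamma2^t\rfloor$ for all rational $\gamma$. The limits agree, by norm convergence \cite{HK,Leibman,WZ}. For $N\le N'\le2N$ we have $|\Avg_{N,w}-\Avg_{N',w}|\lesssim N'/N-1+o(1)$, using the prime number theorem when $w=\Lambda$. So the whole sequence converges. Part (i) follows by density, H\"older's inequality, and the $L^p$ maximal inequalities, $p>1$, for one polynomial along the integers \cite{B1} and the primes \cite{Trojan}.
\end{proof}

\section{Linear averages with a kernel}

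Put $\chi_t=N_t^{-1}\ind{[N_t]}$, and $\psi_\s=\chi_v-\chi_u$ for $\s=(x,u,v)$.

\begin{theorem}[Linear estimate]\label{linear}
Let $\mu$ be $(\lambda,m)$-sparse with $m\ge2$, and attach a $1$-bounded function $K_\s$ on $\Z$ to each segment. Suppose that
\begin{equation}\label{stable}
\Big|\sum_n\psi_\s(n)K(n)\Big|\le\lambda
\end{equation}
for every segment $\s$ and every product $K$ of at most $2^{k^2}$ translates of these functions and their conjugates. Then
\[
\sum_\s\mu(\s)\Big|\sum_n\psi_\s(n)K_\s(n)F(x,n)\Big|\lesssim\lambda^c(\log m)|I_0|.
\]
\end{theorem}

\subsection{Configurations}

Let $C_0$ be large. Discard the segments with an endpoint interval $J$ for which more than $m/\lambda$ intervals $J'\in\mathcal J$ satisfy $|J'|\ge|J|$ and $\operatorname{dist}(J,J')\le2C_0|J'|$. By Markov's inequality such $J$ cover $O(\lambda|I_0|)$ points, so this loss is acceptable. After renaming $m/\lambda$ as $m$, we may assume:
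\begin{equation}\label{few}
\text{for each }x_*\text{, at most }m\text{ scales }t\text{ have }\mu_t(x)>0\text{ for some }|x-x_*|\le C_02^t.
\end{equation}

For $z\in\Z^k$ put $\theta(z)=\sum_iz_i$ and $x(z)=x_0+\sum_ia_iz_i$, where $x_0$ is a fixed integer. A \emph{cube of scale $T$} is a product $Q=Q_1\times\dots\times Q_k$ of dyadic intervals of length $2^T$. Its image under $x$ lies in an interval $I_Q$ of length $O(2^T)$. A function is \emph{free of $z_i$} if it does not depend on that coordinate.

Let $0\le j\le k$ and $U\subset\{j+1,\dots,k\}$. A \emph{configuration} of type $(j,U)$, complexity $H$ and order $D$ is a cube $Q$ together with a function
\[
\Phi(z,\s,y)=K(z,\s,y)\prod_{i=1}^j\phi_i(z,y)\prod_{(i,q)}\phi_{iq}(\sigma_{iq}(z),z,y)
\]
of $z\in Q$, segments $\s$ over $x(z)$, and $y\in\Z$. The last product runs over $1\le i<j<q\le k$ and, if $j\geq 1$, over the pairs $(j,q)$ with $q\in U$. We require that:
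\begin{itemize}
\item each $K(z,\s,\cdot)$ is a product of at most $D$ translates of the kernels and their conjugates;
\item $\phi_i$ is $1$-bounded and free of $z_i$;
\item for each fixed first argument, $\phi_{iq}$ is $1$-bounded and free of $z_i$ and $z_q$;
\item the \emph{selector} $\sigma_{iq}$ takes at most $e^H$ values and is free of $z_q$.
\end{itemize}
If $Q$ has scale $T$, the \emph{value} of the configuration is
\begin{equation}\label{value}
\E_{z\in Q}\sum_{\s=(x(z),u,v):\,v\le T}\mu(\s)\Big|\sum_y\psi_\s(y-\theta(z))\Phi(z,\s,y)\Big|.
\end{equation}

\begin{proposition}[Removing one factor]\label{remove}
Suppose a configuration of type $(j,U)$, with $j\ge1$, has order $D$, complexity $H\ge2+\log m$ and value at least $\delta\in(0,1]$. Put $\Theta=H/\delta$ and suppose $\lambda\le\Theta^{-C}$. Then there is a configuration of order $2D$, complexity $\Theta^C$ and value at least $\Theta^{-C}$. Its type is $(j-1,\{j,\dots,k\})$ if $U=\emptyset$, and $(j,U\setminus\{p\})$ for some $p\in U$ otherwise.
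\end{proposition}

\begin{proof}[Proof of Theorem \ref{linear}]
Take a cube of scale $t_*$ and put
\[
\phi_i(z,y)=f_i\big(x(z)+a_i(y-\theta(z))\big),\qquad K(z,\s,y)=K_\s(y-\theta(z)).
\]
This has type $(k,\emptyset)$. Averaging over $x_0$, we can make its value $\delta$ at least a constant multiple of the sum in the theorem divided by $|I_0|$. At most $k^2$ applications of Proposition \ref{remove} lead to $j=0$, where the value is at most $\lambda$ by \eqref{stable}. Whether or not the condition on $\lambda$ fails along the way, we obtain $\lambda\ge(\delta/(2+\log m))^{C}$. This gives the theorem.
\end{proof}

In both cases of the proposition we write $\Phi$ as the factor to be removed times a remainder $R$. We choose unimodular numbers $\eps(z,\s)$ that remove the absolute values in \eqref{value}, and put $\tau=\lceil C\log\Theta\rceil$ with $C$ large. For a subcube $Q'$ of scale $T'$, an index $q$, and points $z\in Q'$, $\hat z\in Q$, define
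\[
\Val_{Q',q}(z,\hat z)=\max_{\hat\s}\ \E_{z_q\in Q'_q}\sum_{\s:\,v\le T'}\mu(\s)\Big|\sum_y\psi_\s(y-\theta(z))R(z,\s,y)\overline{R(\hat z,\hat\s,y)}\Big|.
\]
Here $\s$ lies over $x(z)$, $\hat\s$ lies over $x(\hat z)$, and an empty maximum is $0$. This quantity is at most $2$ and is free of $z_q$.

\subsection{Removing a factor without a selector}

Suppose $U=\emptyset$. We remove $\phi_j$. Write $z=(z',s)$ with $s=z_j$, and $\hat z=(z',\hat s)$. For fixed $z'$, the variable $y$ ranges over $O(2^T)$ values, and $\phi_j$ is free of $s$. Cauchy--Schwarz gives
\[
\delta^2\lesssim\E_{z'}2^{-T}\sum_y\Big|\sum_{s\in Q_j}\sum_\s\mu(\s)\eps(z,\s)\psi_\s(y-\theta(z))R(z,\s,y)\Big|^2.
\]
Expand the square and both differences $\psi$. The terms are indexed by $(s,\s,t)$ and $(\hat s,\hat\s,\hat t)$, where $t$ and $\hat t$ are endpoints of $\s=(x,u,v)$ and $\hat\s$.

If $t\le\hat t\le v+\tau$, then $\s$ contains a scale in $[\hat t-\tau,\hat t]$. The sum over $y$ is $O(2^{-\hat t})$ and vanishes unless $|s-\hat s|\le2^{\hat t+1}$. Summing over $(s,\s)$ with (S2), and then over $(\hat s,\hat\s)$ with (S1), shows that these terms contribute $O(\tau\lambda)$.

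Up to symmetry, all other terms have $\hat t>v+\tau$. This condition does not involve $t$, so we may reassemble $\psi_\s$. Replace $\chi_{\hat t}(y-\theta(\hat z))$ by $\chi_{\hat t}(s-\hat s)$. The error is $O(2^{-\hat t})$ and occurs for $O(2^{\hat t-\tau})$ values of $s$, so it contributes $O(2^{-\tau})$. Let $Q^t(z)$ be the cube of scale $t-\tau$ containing $z$. Renaming $\hat t$ as $t$, we obtain
\[
\delta^2\lesssim\E_{z\in Q}\sum_{\tau<t\le T}2^{-t}\sum_{\hat s}\mu_t(x(\hat z))\Val_{Q^t(z),j}(z,\hat z),
\]
where $\hat s\in Q_j$ is within $2^{t+1}$ of the $j$th side of $Q^t(z)$.

For a cube $Q'$ of scale $t-\tau$, let $\omega(Q')$ be $2^{-t}$ times the sum of $\mu_t$ over the points of $I_Q$ within $C2^t$ of $x(Q')$. By (S1), $\E_z\sum_t\omega(Q^t(z))\lesssim1$. By \eqref{few}, for each $z$ at most $m$ terms of this sum are nonzero. Hence some $Q'$ satisfies
\[
\E_{z\in Q'}2^{-t}\sum_{\hat s}\mu_t(x(\hat z))\Val_{Q',j}(z,\hat z)\gtrsim\delta^2\big(\omega(Q')+1/m\big).
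\]
For each $z$ we have $2^{-t}\sum_{\hat s}\mu_t(x(\hat z))\le\omega(Q')$. So for a proportion $\gtrsim\delta^2$ of the $z'$, there are $\gtrsim\delta^22^t/m$ values of $\hat s$ with $\Val\gtrsim\delta^2$. All candidates $\hat s$ lie in one interval of length $O(2^t)$. By random sampling, a single list of $O(m/\delta^2)$ candidates contains a successful one for half of these $z'$.

Choose $\hat s$ from this list, and a maximizing $\hat\s$, as functions of $z'$. Then $R(z,\s,y)\overline{R(\hat z,\hat\s,y)}$ has value $\gtrsim\delta^4$ on $Q'$. For each $i<j$, collect the factors of $\overline{R(\hat z,\hat\s,y)}$ with first index $i$ into a new factor $\phi_{ij}$. Its selector records the position of $\hat s$ in the list and all the values $\sigma_{iq}(\hat z)$. It is free of $z_j$, and once it is fixed the factor is free of $z_i$ and $z_j$. At unsuccessful $z'$ we use any list entry and any admissible kernel factor. This proves Proposition \ref{remove} for $U=\emptyset$.

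\subsection{Resampling the selectors}

Now fix $p\in U$. Put $V=U\setminus\{p\}$ and $\sigma=(\sigma_{jq})_{q\in V}$.

By (S1) and (S2), for any $B\le1/\lambda$ there are scales $T=t_0\ge t_1\ge\dots\ge t_B=0$ such that the segments over $I_Q$ with $t_{i+1}<v\le t_i$ have weight $O(2^T/B)$ for each $i$. We call this a \emph{division into $B$ windows}. A segment is \emph{in window $i$} if $t_{i+1}<u<v\le t_i$, and $\mu^{(i)}(x)$ is the weight of such segments over $x$. Those in no window contribute $O(B\lambda)$ to \eqref{value}. Since every $a_q$ is nonzero,
\begin{equation}\label{spread}
\E_{z_q\in Q_q}\mu^{(i)}(x(z))\lesssim1/B\qquad\text{on every coordinate line of }Q.
\end{equation}

Given a function $Z$ on $Q$, let $\Prob_{i,z}$ be the law of the point $\hat z$ obtained from $z$ by resampling $z_j$ uniformly in $I_{t_i}(z_j)$, conditioned on $Z(\hat z)=Z(z)$. Let $\pi_i(z)$ be the probability of this conditioning event.

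\begin{lemma}[Resampling lemma]\label{decouple}
There are $B,M\le\Theta^C$, a division into $B$ windows, and a function $Z$ that is free of $z_p$ and determines $\sigma_{jp}$, with the following properties. For each $i$ there are sets $G_i\subset G_i'\subset Q$, with $G_i'$ free of $z_p$, and functions $\hat\sigma^i(z,\xi)=(\hat\sigma^i_q(z,\xi))_{q\in V}$ of an auxiliary random variable $\xi$, with $\hat\sigma_q^i$ free of $z_q$, such that:
\begin{itemize}
\item[(a)] $\sum_i\E_{z\in Q}\mu^{(i)}(x(z))\ind{z\notin G_i}\le\delta/10$;
\item[(b)] $\pi_i\ge e^{-M}$ on $G_i'$, and $\Prob_{i,z}(\hat z\in G_i',\ \hat z_j\in I')\le2\cdot2^{t_{i+1}-t_i}$;
\item[(c)] $\Prob_{i,z}(\hat z\in G_i,\ \hat z_j\in I',\ \sigma(\hat z)=\upsilon)\le M2^{t_{i+1}-t_i}\,\Prob_\xi(\hat\sigma^i(z,\xi)=\upsilon)$.
\end{itemize}
Here $z$ and $\upsilon$ are arbitrary, and $I'$ is any dyadic interval of length $2^{t_{i+1}}$.
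\end{lemma}

\begin{proof}
For a random variable $Y$ and a partition $\mathcal F$, write $\Prob(Y|\mathcal F)$ for the conditional probability of the value that $Y$ actually takes. Suppose $\mathcal F'$ refines $\mathcal F$, and put $\varrho=\Prob(Y|\mathcal F)/\Prob(Y|\mathcal F')$. Then $\E\varrho\le1$, and $-\E\log\varrho$ is the drop in conditional Shannon entropy. Since $\varrho-1-\log\varrho\ge0$, with a value above $1/6$ when $\varrho<1/2$,
\begin{equation}\label{entropy}
\Prob(\varrho>M_0)\le1/M_0,\qquad\Prob(\varrho<1/2)\le6\big(\Ent(Y|\mathcal F)-\Ent(Y|\mathcal F')\big).
\end{equation}

\emph{Parameters.} Let $r=|V|$, $\eta=c\delta$ and $K_r=1$. For $b=r-1,\dots,0$, put $h_b=rH(rK_{b+1})^r$, let $B_b$ be the least power of two above $h_b/\eta$, and put $K_b=\lceil h_bB_b/\eta\rceil$. Put $h=H((r+1)K_0+1)^r$, let $B$ be the least power of two above $h/\eta$, and put $M_0=B/\eta$. All these numbers are at most $\Theta^C$, and each $B_b$ divides $B$.

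\emph{Samples.} For each $q\in V$ and each \emph{layer} $b\in\{0,\dots,r\}$, choose a number uniformly in $[K_b]$ and draw that many uniform samples from $Q_q$. All choices are independent of each other and of a uniform point $z\in Q$.

For $S\subset V$, let $X_{S,b}$ be the array of points obtained from $z$ by replacing each coordinate in $V\setminus S$ by a sample from a layer $\ge b$, in all possible ways. Let $Z_S$ be the array of values of $\sigma_{jp}$ on $X_{S,0}$, and put $Z=(Z_S)_{S\subset V}$. For $S\subsetneq V$, let $Y_S$ be the array of values of the $\sigma_{jq}$, $q\in V\setminus S$, on $X_{S,|S|+1}$.

Then $Z$ takes at most $e^h$ values and $Y_S$ at most $e^{h_{|S|}}$. Both $Z_S$ and $Y_S$ are free of $z_q$ for $q\in V\setminus S$, and $Y_{V\setminus\{q\}}=\sigma_{jq}(z)$.

Conditional probabilities and entropies below are taken in the variable $z_j$, with the other coordinates and the samples fixed. Write $\mathcal I_i=I_{t_i}(z_j)$. Order the proper subsets of $V$ by a linear order $\prec$ that respects size, and put
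\begin{align*}
\mathsf p_i^S&=\Prob\big(Y_S\mid(Z_{S'})_{S'\subset S},\,(Y_{S'})_{S'\subsetneq S},\,\mathcal I_i\big),\\
\mathsf q_i^S&=\Prob\big(Y_S\mid Z,\,(Y_{S'})_{S'\prec S},\,\mathcal I_i\big).
\end{align*}

\emph{Pinning.} We claim that, for each fixed $i$,
\begin{equation}\label{pin}
\Prob(\mathsf q_i^S>2\mathsf p_i^S)\lesssim h_{|S|}/K_{|S|},
\end{equation}
where the probability is over $z$ and the samples. For $S\subset W\subset V$, let $\mathcal F_W$ be generated by $\mathcal I_i$, the $Z_{S'}$ with $S'\subset W$, and the $Y_{S'}$ with $S'\subset W$, $|S'|\le|S|$, $S'\ne S$. Then $\mathcal F_S$ is the conditioning in $\mathsf p_i^S$, and $\mathcal F_V$ refines the one in $\mathsf q_i^S$.

Take $q\in V\setminus W$. Neither $Y_S$ nor $\mathcal F_W$ involves $z_q$, so we may regard $z_q$ as one more sample for coordinate $q$ in layer $|S|$. Adding it leaves $Y_S$ unchanged, because $Y_S$ uses only higher layers. It enlarges $Z_{S'}$ to include $Z_{S'\cup\{q\}}$, and for $|S'|<|S|$ it enlarges $Y_{S'}$ to include $Y_{S'\cup\{q\}}$. So the enlarged $\mathcal F_W$ refines $\mathcal F_{W\cup\{q\}}$.

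The expected entropy drops caused by successive samples in this layer sum to at most $h_{|S|}$, and the number of samples is uniform in $[K_{|S|}]$. Therefore
\[
\E\big(\Ent(Y_S|\mathcal F_W)-\Ent(Y_S|\mathcal F_{W\cup\{q\}})\big)\le h_{|S|}/K_{|S|}.
\]
Summing along a chain from $S$ to $V$ and using \eqref{entropy} proves \eqref{pin}.

\emph{The good sets.} Note that $\pi_i=\Prob(Z|\mathcal I_i)$. Let $G_i'$ be the set where $\pi_{i+1}\le2\pi_i$ and $\pi_i\ge e^{-h}/M_0$. Then (b) follows from Bayes' formula. By \eqref{entropy}, the expected number of $i$ violating the first condition is $O(h)$. These violations are free of $z_p$, so by \eqref{spread} they contribute $O(h/B)=O(\eta)$ to the sum in (a). The second condition fails for some $i$ with probability at most $B/M_0=\eta$.

For each $S$, group the windows into $B_{|S|}$ equal consecutive blocks, and let $i^-\le i<i^+$ be the ends of the block containing window $i$. Let $G_i\subset G'_i$ be the set where, for all $S$,
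\begin{equation}\label{four}
\mathsf q^S_{i+1}\le M_0\mathsf q^S_{i^+},\qquad\mathsf q^S_{i^+}\le2\mathsf p^S_{i^+},\qquad\mathsf p^S_{i^+}\le2\mathsf p^S_{i^-},\qquad\mathsf p^S_{i^-}\le M_0\mathsf p^S_i.
\end{equation}
By \eqref{entropy}, the first or last inequality fails for some $i$ with probability $O(B/M_0)=O(\eta)$. By \eqref{pin}, the second fails for some block with probability $O(B_{|S|}h_{|S|}/K_{|S|})=O(\eta)$. The third fails for an expected number $O(h_{|S|})$ of blocks. Those failures are free of some $z_q$, since $S\ne V$. By \eqref{spread} they contribute $O(h_{|S|}/B_{|S|})=O(\eta)$ to the sum in (a). We can therefore fix the samples so that (a) holds.

\emph{The new selectors.} Use independent random seeds $\xi=(\xi_S)$ to generate $\hat Y_S$ in the order $\prec$. Draw $\hat Y_S$ from the conditional law defining $\mathsf p_i^S$, given the true values of $\mathcal I_i$ and $(Z_{S'})_{S'\subset S}$ and the already generated $(\hat Y_{S'})_{S'\subsetneq S}$. Use a fixed default value if the conditioning event is empty. By induction, $\hat Y_S$ is free of $z_q$ for $q\in V\setminus S$. Put $\hat\sigma^i_q=\hat Y_{V\setminus\{q\}}$.

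The joint law of the $\hat Y_S$ is $\prod_S\mathsf p_i^S$. The joint law of the $Y_S$ given $Z$ and $\mathcal I_{i+1}$ is $\prod_S\mathsf q_{i+1}^S$. On $G_i$ the latter is at most $(4M_0^2)^{2^r}$ times the former, by \eqref{four}. Multiply by the bound in (b), and sum over the values of $(Y_S)$ that give $\sigma=\upsilon$. This proves (c).
\end{proof}

\subsection{Removing a factor with a selector}

We now remove $\phi_{jp}(\sigma_{jp}(z),z,y)$. By Lemma \ref{decouple}(a) and pigeonholing, there are $i$ and a cube $Q'$ of scale $t_i$ on which the points of $G_i$ and the segments in window $i$ have value at least $\delta_1=\delta/(2B)$. Put $L=2^{t_i}$, and write $z=(z',s,b)$ with $s=z_j$ and $b=z_p$.

Divide the scales for $Q'$ into $B'=\lceil C\delta_1^{-2}\rceil$ windows, with ends $t'_0\ge t'_1\ge\cdots$. Say that a segment of window $i$ has \emph{class $a$} if $t'_{a+1}+\tau<u<v\le t'_a$. Segments with no class contribute $O(B'\tau\lambda)$, and we discard them.

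\emph{Cauchy--Schwarz.} Fix $z'$. Let $\pi(\zeta)$ be the proportion of $s\in Q'_j$ with $Z=\zeta$, and put
\[
W_{\zeta,a}(y)=\frac L{\pi(\zeta)}\E_{s\in Q_j',\,b\in Q_p'}\ind{Z=\zeta}\ind{G_i}(z)\sum_{\s\text{ of class }a}\mu(\s)\eps(z,\s)\psi_\s(y-\theta(z))R(z,\s,y).
\]
The removed factor depends only on $z'$, $\zeta$ and $y$. Hence
\begin{equation}\label{cs}
\delta_1^2\lesssim\E_{z'}\sum_\zeta\pi(\zeta)\frac1L\sum_y\Big|\sum_aW_{\zeta,a}(y)\Big|^2.
\end{equation}

We claim that $|W_{\zeta,a}(y)|\lesssim1/B'$. If an endpoint $t$ contributes at $y$, then $\theta(z)=y+O(2^t)$, so
\[
x(z)=(a_j-a_p)s+x_1+O(2^t)
\]
with $x_1$ depending only on $z'$ and $y$. As $a_j\ne a_p$, a given value of $x(z)$ confines $s$ to an interval of length $O(2^t)$, and $s$ then determines $b$. Since $t>t_{i+1}$, Lemma \ref{decouple}(b) bounds the conditional probability of these $s$ by $O(2^t/L)$. Each segment of class $a$ over $I_{Q'}$ therefore contributes $O(\mu(\s)/L)$, which proves the claim.

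So the terms of \eqref{cs} with equal classes contribute $O(1/B')$. Hence for some $a$, the pairing of $W_{\zeta,a}$ with $\sum_{a'<a}W_{\zeta,a'}$ contributes $\gtrsim\delta_2:=\delta_1^4$. Put $t^\circ=t'_a$. Expand this pairing in terms of $(z,\s)$ and $(\hat z,\hat\s)$, where $\hat z=(z',\hat s,\hat b)$. The segment $\s$ has $v\le t^\circ$, while both endpoints $t$ of $\hat\s$ exceed $t^\circ+\tau$. Replacing $\chi_t(y-\theta(\hat z))$ by $\chi_t(s+b-\hat s-\hat b)$ costs $O(2^{-\tau})$, as one sees by averaging first in $b$.

Let $Q''$ be the cube of scale $t^\circ$ containing $z$, and let $s^\circ$ be the value of $s+b-\hat b$ at its lowest corner. Put $\tilde\chi_t=2^{-t}\ind{[-2^{t+2},2^{t+2}]}$ and, for $\hat s\in Q'_j$,
\[
\omega(\hat s)=\frac{\ind{Z(\hat z)=Z(z)}\ind{G_i}(\hat z)}{\pi_i(z)}\sum_{\max(t^\circ,t_{i+1})<t\le t_i}\mu_t(x(\hat z))\tilde\chi_t(\hat s-s^\circ).
\]
This depends on $b$ only through $Q''$. We have shown that
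\begin{equation}\label{paired}
\delta_2\lesssim\E_{z\in Q'}\E_{\hat b\in Q'_p}\sum_{\hat s}\omega(\hat s)\Val_{Q'',p}(z,\hat z).
\end{equation}

\emph{Three bounds for $\omega$.} First, averaging in $b$ gives $\E\sum_{\hat s}\omega(\hat s)\lesssim1$.

Second, whenever the scale $t$ contributes, $x(\hat z)$ lies within $C_02^t$ of a point determined by $Q''$ and $\hat b$. By \eqref{few} and Lemma \ref{decouple}(b), we have $\omega\le e^M\beta$, where $\beta$ is a sum of at most $m$ functions $\tilde\chi_t(\cdot-s^\circ)$. The measure $\beta$ has mass $O(m)$ and depends only on $Q''$ and $\hat b$.

Third, fix $z',s,\hat b$. Put $\omega_\upsilon=\sum_{\sigma(\hat z)=\upsilon}\omega(\hat s)$ and $\hat\sigma=\hat\sigma^i((z',s,\hat b),\xi)$. Then
\begin{equation}\label{carleson}
(\E_b\,\omega_\upsilon^2)^{1/2}\lesssim M\,\Prob_\xi(\hat\sigma=\upsilon).
\end{equation}
Indeed, $\omega_\upsilon\lesssim\sum_t(\tilde\chi_{t+1}*\beta_t)(s+b-\hat b)$ for certain nonnegative functions $\beta_t$ on $Q'_j$ that do not depend on $b$, with $t>t_{i+1}$. By (S1) and Lemma \ref{decouple}(c), $\sum_t\beta_t$ has average at most $2M\Prob_\xi(\hat\sigma=\upsilon)$ on each dyadic interval $I'$ of length $2^{t_{i+1}}$. For $\varphi\ge0$, the supremum of $\tilde\chi_{t+1}*\varphi$ on $I'$ is at most a constant times the infimum on $I'$ of the Hardy--Littlewood maximal function of $\varphi$. So \eqref{carleson} follows by duality from the maximal inequality on $\ell^2$.

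\emph{Choosing the second point.} Call $\upsilon$ \emph{useful} for $(z,\hat b)$ if
\[
\beta\{\hat s\in Q_j':\ \sigma(\hat z)=\upsilon,\ \Val_{Q'',p}(z,\hat z)\ge c\delta_2\}\ge c\delta_2e^{-M-kH}.
\]
There are at most $e^{kH}$ values $\upsilon$. By the first two bounds, those that are not useful contribute $O(c\delta_2)$ to \eqref{paired}. For small $c$, \eqref{carleson} and Cauchy--Schwarz now give
\[
\delta_2\lesssim\E\sum_{\upsilon\text{ useful}}\omega_\upsilon\lesssim M\,\Prob_{z,\hat b,\xi}(\hat\sigma\text{ is useful})^{1/2}.
\]
Fix $\xi$, $\hat b$ and $Q''$ so that $\hat\sigma$ is useful for a proportion $\gtrsim(\delta_2/M)^2$ of the $z\in Q''$. This event is free of $z_p$. Sample a list of $O(m\delta_2^{-1}e^{M+kH})$ points from the normalized restriction of $\beta$ to $Q'_j$. For some such list, half of these $z$ have an entry $\hat s$ with $\sigma(\hat z)=\hat\sigma$ and $\Val\ge c\delta_2$. Choose such an entry, and a maximizing $\hat\s$, free of $z_p$. At the other points use any entry and any admissible kernel factor.

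At the successful points, the product $R(z,\s,y)\overline{R(\hat z,\hat\s,y)}$ has the required form:
\begin{itemize}
\item The factor $\overline{\phi_j(\hat z,y)}$ does not involve $\hat s$, and is absorbed into $\phi_j$.
\item For $q\in V$, the factor $\overline{\phi_{jq}(\hat\sigma_q,\hat z,y)}$ does not involve $\hat s$ either. It is absorbed into $\phi_{jq}$, with selector $(\sigma_{jq},\hat\sigma_q)$. This selector is free of $z_q$ by Lemma \ref{decouple}.
\item For $i'<j$, all factors of $\overline{R(\hat z,\hat\s,y)}$ with first index $i'$ are absorbed into $\phi_{i'p}$. We append to its selector the position of $\hat s$ in the list and the values $\sigma_{i'q}(\hat z)$, all of which are free of $z_p$.
\end{itemize}
These formulas define a configuration of type $(j,V)$ on all of $Q''$. Its value is $\gtrsim\delta_2^3/M^2$, and its complexity is $O(M+H+\log(m/\delta_2))$. This completes the proof of Proposition \ref{remove}.\qed

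\section{Approximants}

\subsection{The weight}

For a prime $p$ put $\xi_p(n)=\frac p{p-1}\ind{p\nmid n}-1$, and put $\xi_q=\prod_{p\mid q}\xi_p$ for squarefree $q$. When $w=\Lambda$, let $w_Q=\sum_{q\le Q}\xi_q$ be the Heath-Brown approximant. When $w=1$, let $w_Q=1$. From now on $Q$ denotes a number.

The function $w_Q$ is a combination of rational linear phases with denominators at most $Q$ and coefficients of total size at most $Q$. By \cite[Lemma 4.6]{KMTT}, $\|w_Q\|_{L^p[N]}\lesssim_p\log^{C_p}Q$.

\begin{lemma}\label{weight}
Fix $s$ and $A$. If $2\le Q\le Q'\le N^c$, then $\|w_{Q'}-w_Q\|_{U^s[N]}\lesssim Q^{-c}$. If $2\le Q\le\log^AN$, then $\|w-w_Q\|_{U^s[N]}\lesssim_AQ^{-c}$. Here $c$ depends only on $s$.
\end{lemma}

\begin{proof}
Let $S\subset\{0,1\}^s$ be nonempty. The mean of $\prod_{\omega\in S}\xi_p(n+\omega\cdot h)$ vanishes if $|S|=1$. Otherwise it is $O(p^{-2})$, because the forms are pairwise independent and $\E|\xi_p|=O(1/p)$. So if $\theta$ is any finite sum of distinct $\xi_q$ with $q>Q$, the mean of $\prod_{\omega}\theta(n+\omega\cdot h)$ has size at most
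\[
\sum_{q>Q}q^{-2}\prod_{p\mid q}C\lesssim Q^{-1/2}.
\]
With \eqref{periodic}, this proves the first claim.

Let $\Lambda_z=\prod_{p\le z}(1+\xi_p)$ with $z=\exp(\log^{1/10}N)$. Leng \cite{Leng} proved that $\|\Lambda-\Lambda_z\|_{U^s[N]}\lesssim_{A'}\log^{-A'}N$ for all $A'$. The bound above applies to $\theta=\Lambda_z-w_Q$, so it remains to compare the cube average of this $\theta$ with its mean.

Expand the cube product. Each term contains the indicator that no $p\le z$ divides any of certain forms $n+\omega\cdot h$. Truncate inclusion--exclusion for this indicator at $u=\lceil\sqrt{\log N}\rceil$ primes. By Bonferroni's inequalities the error is majorized by the terms with exactly $u$ primes, whose mean is at most $(C\log\log z)^u/u!\lesssim e^{-u}$. Both the truncated sum and the majorant satisfy \eqref{periodic} with $L_0=(z^uQ)^C=N^{o(1)}$. The total discrepancy is $O(e^{-u}\log^{O_A(1)}N)$, which is acceptable.
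\end{proof}

\subsection{The functions}

Fix a small $\rho>0$. For large $Q$, the Ionescu--Wainger theorem \cite{IW} provides a set $\Sigma_Q\subset\Q/\Z$ with the following properties. It contains all fractions with denominator at most $Q$, and all its denominators are at most $\exp(Q^\rho)$. If $\mathfrak m$ is an $L^p(\R)$ multiplier of norm $O(1)$, where $1<p<\infty$, supported in $|\xi|\le\exp(-Q^{2\rho})$, then $\sum_{\alpha\in\Sigma_Q}\mathfrak m(\xi-\alpha)$ is an $\ell^p(\Z)$ multiplier of norm $O(\log^CQ)$. Constants here depend on $p$ and $\rho$.

For a $1$-bounded $g$ and an interval $I$, define the trigonometric polynomial
\[
\Pi_{Q,I}g(x)=\sum_{\alpha\in\Sigma_Q}e(\alpha x)\,\E_{y\in I}g(y)e(-\alpha y).
\]
Let $\Pi_{Q,r}g$ equal $\Pi_{Q,I}g$ on each interval $I$ of length $2^r$ in a fixed translate of the dyadic grid. Call an interval \emph{long} if its length is at least $\exp(Q^{3\rho})$.

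\begin{lemma}\label{project}
If $p$ is even, $Q$ is large and $I,J$ are long, then $\|\Pi_{Q,I}g\|_{L^p(J)}\lesssim\log^CQ$. Moreover, for $\ell\ge1$,
\begin{equation}\label{square}
\sum_r\sum_{x\in J}|\Pi_{Q,r}g(x)-\Pi_{Q,r+\ell}g(x)|^2\lesssim\ell|J|,
\end{equation}
where the sum is over $\exp(Q^{3\rho})\le2^r\le2^{-\ell}|J|$.
\end{lemma}

\begin{proof}
Take a smooth kernel at scale $|I|$ that equals $1/|I|$ on $[-|I|,|I|]$. Smoothly cut off its Fourier transform at $|I|^{-1/2}$, which changes the kernel by $O(|I|^{-10})$. Applying the Ionescu--Wainger theorem to $g\ind I$ gives the first bound for $J=I$, and \eqref{periodic} extends it to all long $J$.

By \eqref{periodic}, on a long interval the $L^2$ norm of a polynomial with frequencies in $\Sigma_Q$ is comparable to the $\ell^2$ norm of its coefficients. Hence the coefficient vectors of $\Pi_{Q,I}g$ form a bounded $\ell^2(\Sigma_Q)$-valued martingale in $I$. Orthogonality of its increments gives \eqref{square}.
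\end{proof}

For $P$ one of the $P_j$, write $\mathrm H_NG(x)=(\E_{n\in[N]}|G(x+P(n))|^2)^{1/2}$.

\begin{lemma}\label{improve}
There are $\kappa\in(0,1)$ and an even $p$ such that, whenever $|I|$ is comparable to $N^{\deg P}$,
\[
\|\mathrm H_NG\|_{L^4(I)}^4\lesssim\|G\|_{L^2(I^*)}^{2+\kappa}\|G\|_{L^p(I^*)}^{2-\kappa}.
\]
\end{lemma}

\begin{proof}
The improving inequality of \cite{HKLMY} (see also \cite[Proposition 6.21]{KMT}) says that averaging along $P$ maps $L^r(I^*)$ boundedly to $L^2(I)$ for some $r<2$. Apply it to $|G|^2$, and interpolate $L^{2r}$ between $L^2$ and $L^p$ with $p$ large.
\end{proof}

\section{Minor arc estimates}

We need an auxiliary variable. Let $Y$ be a finite abelian group, and let $\mathbf a_i=(a_i,b_i)\in\Z\times Y$, with $\mathbf a_0=0$. In this section $\mathbf x=(x,y)\in\Z\times Y$ and $F(\mathbf x,n)=\prod_{i=0}^kf_i(\mathbf x+n\mathbf a_i)$. For an interval $I$ of length $N^{d_l}$, put
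\[
\Gamma(\theta)=\E_{\mathbf x\in I\times Y}\E_{n\in[N]}\theta(n)F(\mathbf x,n)\prod_{j=1}^lg_j(x+P_j(n)).
\]
Until Corollary \ref{minor}, all the $f_i$ and $g_j$ are $1$-bounded, $0<\delta<1/2$, and $N\ge\delta^{-C}$. A quantity is \emph{large} if it is at least $\delta^{O(1)}$. A real number $\alpha$ is \emph{$r$-major} if $\|q\alpha\|_{\R/\Z}\le\delta^{-O(1)}N^{-r}$ for some $1\le q\le\delta^{-O(1)}$.

\subsection{Standard inputs}

Shift $(\mathbf x,n)$ by $\sum_{i=0}^kh_i(\mathbf a_i,-1)$. The $i$th factor of $F$ does not depend on $h_i$. So Cauchy--Schwarz gives, for any kernel $K$ and intervals $J,J'$ of length at least $L/\eta$,
\begin{equation}\label{box}
|\E_{\mathbf x\in J\times Y,\,n\in J'}K(x,n)F(\mathbf x,n)|\le\Box(K)^{2^{-k-1}}+O(\eta\|K\|_\infty),
\end{equation}
where
\[
\Box(K)=\E_{(x,n)\in J\times J'}\E_{h^0,h^1\in[L]^{k+1}}\prod_{\omega\in\{0,1\}^{k+1}}\mathcal C^{|\omega|}K\Big((x,n)+\sum_{i=0}^kh_i^{\omega_i}(a_i,-1)\Big).
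\]
We also use the following known results.
\begin{itemize}
\item[(K1)] \emph{Weyl's inequality} \cite{GT}. Let $R$ be a real polynomial of bounded degree in boundedly many variables. Suppose $e(R)$ has a large average over a box $\prod_i[L_i]$ with $\delta^{O(1)}N\le L_i\le N$. Then the coefficient of each monomial of degree $r\geq1$ is $r$-major.
\item[(K2)] \emph{Gowers control} \cite{KKL}. If $l\ge1$, $|\Gamma(1)|$ is large, and $g_l$ is supported on an interval of length $O(N^{d_l})$, then $\|g_l\|_{U^s}$ is large for some $s=O(1)$. To apply the main theorem of \cite{KKL}, lift $\mathbf a_i$ to $(a_i,e_i)\in\Z^{k+1}$. Every direction in the resulting box norm is then the leading coefficient of $P_l$, at scale $N^{d_l}$.
\item[(K3)] \emph{Degree lowering lemmas} \cite[Section 6]{PP}. Let $D=\E_\pi D_\pi$ be an average of $1$-bounded functions supported on an interval of length $O(M)$. Suppose $M^{-1}|\sum_x\Delta_hD(x)e(\phi(h)x)|$ is large for all $h$ in a set $\mathcal H\subset\Z^r$ with $|\mathcal H|/M^r$ large. Then
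\[
M^{-1}\Big|\sum_x\E_\pi\Delta_{h^0-h^1}D_\pi(x)e(\partial\phi\,x)\Big|,\qquad\partial\phi=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\phi(h^\omega),
\]
is large for a large proportion of $(h^0,h^1)\in\mathcal H^2$. If also $\phi=\sum_i\phi_i$ with $\phi_i$ free of $h_i$, then $\|D\|_{U^{r+1}}$ is large.
\item[(K4)] \emph{The inverse theorem for distinct degrees} \cite{Peluse,KMPWW}. Suppose $k=a_1=1$, $Y$ is trivial, and $|\Gamma(1)|$ is large. Then for each $j$ there are $q\le\delta^{-O(1)}$, $N'\ge\delta^{O(1)}N^{d_j}$ and an interval $I'$ of length $N^{d_l}$ such that
\begin{equation}\label{structure}
\E_{x\in I'}|\E_{h\in[N']}g_j(x+qh)|\quad\text{is large}.
\end{equation}
The multidimensional theorem of \cite{KMPWW} gives this on composing the functions with the sum of the coordinates.
\item[(K5)] \emph{Control by the weight}. For $1$-bounded $\theta$ and some $s=O(1)$, we have $|\Gamma(\theta)|\lesssim\|\theta\|_{U^s[N]}^c+o(1)$ \cite[Lemma 3.5]{FHK}. When $Y$ is trivial, the error is $O(N^{-c})$ \cite[Section 4]{Ter}.
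\end{itemize}

\subsection{An inverse theorem for the nonlinear iterates}

\begin{lemma}\label{lower}
Let $R$ be a real polynomial of bounded degree with $|\Gamma(e(R))|\ge\delta$. Partition $I$ into intervals $J$ of length $N$. For a large proportion of them there is a polynomial $R'=R+\sum_j\alpha_jP_j$ for which
\[
\E_{\mathbf x\in J\times Y}|\E_{n\in[N]}e(R'(n))F(\mathbf x,n)|
\]
is large. For any such $R'$ and any $r>k$, the coefficient of $n^r$ in $R'$ is $r$-major.
\end{lemma}

\begin{proof}
For the last assertion, apply \eqref{box} with $K=e(R'(n))$ and $L=\delta^{O(1)}N$. In the resulting phase, the monomial $n^{r-k-1}h_0^0\cdots h_k^0$ has coefficient $\pm r!/(r-k-1)!$ times the coefficient in question. Now use (K1).

We prove the first assertion by induction on $l$; it is trivial for $l=0$. Put $M=N^{d_l}$ and write $\Gamma(e(R))=M^{-1}\sum_xg_l(x)D(x)$. Thus $D=\E_{n,y}D_{n,y}$, where
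\[
D_{n,y}(x+P_l(n))=e(R(n))\ind I(x)F(\mathbf x,n)\prod_{j<l}g_j(x+P_j(n)).
\]
By Cauchy--Schwarz, $\Gamma(e(R))$ stays large when $g_l$ is replaced by $\bar D$. A further Cauchy--Schwarz in $(n,y)$ removes $e(R)$ and applies $\Delta_h$ in the variable $x$ to every function. Applying (K2) for a large proportion of $h$ shows that $\|D\|_{U^s}$ is large for some $s=O(1)$.

Suppose $s\ge3$. By the $U^2$ inverse theorem, the hypothesis of (K3) holds with $r=s-2$. Substitute $x+P_l(n)$ for $x$ in its conclusion. The result is an average of the present type, with $l-1$ nonlinear iterates and phase $\partial\phi\,P_l(n)$. Pass to a subinterval of length $N^{d_{l-1}}$. Since $d_l>\max(k,d_{l-1})$, the induction hypothesis shows that $\partial\phi$ is $d_l$-major.

By pigeonholing, $\partial\phi$ lies within $\delta^{C}/M$ of a fixed number for a large proportion of the pairs, where $C$ is as large as we need. Fix a suitable $h^1$. On a large proportion of $\mathcal H$, the function $\phi$ is then within $\delta^C/M$ of a sum of functions each free of one coordinate. By (K3), $\|D\|_{U^{s-1}}$ is large.

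Iterating, $\|D\|_{U^2}$ is large. Hence $\Gamma(e(R))$ stays large when $g_l(x)$ is replaced by some $e(\alpha_lx)$. Absorb $e(\alpha_lx)$ into $f_0$ and $\alpha_lP_l$ into $R$, split $I$ into intervals of length $N^{d_{l-1}}$, and apply the induction hypothesis.
\end{proof}

\begin{proposition}\label{inverse}
If $|\Gamma(e(\beta\,\cdot))|\ge\delta$ for some real $\beta$, then \eqref{structure} holds for every $j$, with parameters as in \textup{(K4)}.
\end{proposition}

\begin{proof}
We remove the linear iterates one at a time, keeping the $g_j$. Suppose at least one remains. Absorb $e(\beta n)$ into $f_0$ and $f_k$. Let $D$ be the dual function at the position $\mathbf x+n\mathbf a_k$, defined as in the previous proof but without averaging in $y$. The average stays large with $\bar D$ in place of $f_k$.

Apply Lemma \ref{lower} with $R=0$. Inspecting the degrees $d_l,\dots,d_1$ in turn shows that each $\alpha_j$ is $d_j$-major. So $e(R')$ is nearly constant on progressions of step $\delta^{-O(1)}$ and length $\delta^{O(1)}N$. Pigeonholing over the intervals $J$, we find a progression $\mathcal P\subset[N]$ and a $1$-bounded $f_0'$ supported on $I\times Y$ such that
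\[
\Big|\E_{\mathbf x\in I\times Y}\E_{n'\in[N]}\ind{\mathcal P}(n')f_0'(\mathbf x)\prod_{0<i<k}\overline{f_i(\mathbf x+n'\mathbf a_i)}\;D(\mathbf x+n'\mathbf a_k)\Big|
\]
is large. Expand $D$ as an average over $n$, and put $n'=n+h$ and $\tilde{\mathbf x}=\mathbf x+h\mathbf a_k$. The base point of $D$ becomes $\tilde{\mathbf x}$, and
\[
\mathbf x+n'\mathbf a_i=\tilde{\mathbf x}+n\mathbf a_i+h(\mathbf a_i-\mathbf a_k).
\]
For some $h$ we therefore obtain a large average with $k-1$ linear iterates, the same $g_j$, and weight $\ind{\mathcal P}(n+h)$. Smoothing the ends of $\mathcal P$ and taking a Fourier expansion replaces this weight by a linear phase.

When no linear iterate remains, fix $y$, write $e(\beta n)=e(\beta(x+n))e(-\beta x)$, and apply (K4).
\end{proof}

Let $\|g\|_{j,Q}$ be the supremum of $\E_{x\in I'}|\E_{h\in[N']}g(x+qh)|$ over $q\le Q$, $N'\ge N^{d_j}/Q$, and intervals $I'$ of length $N^{d_l}$.

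\begin{corollary}\label{minor}
There are $s$, an even $p$, and $c>0$ with the following property. Suppose that the $f_i$ and $g_j$ have normalized $L^p$ norm at most $1$ over every interval of length $N^{d_l}$, that $\|\theta\|_{L^p[N]}\le1$, and that $2\le Q\le N^c$. If $Y$ is trivial, then
\begin{align}
|\Gamma(\theta)|&\lesssim(\|\theta\|_{U^s[N]}+1/N)^c,\label{m1}\\
|\Gamma(e(\beta\,\cdot))|&\lesssim(\|g_j\|_{j,Q}+1/Q)^c,\label{m2}\\
|\Gamma(w_Q)|&\lesssim(\log^CQ)(\|g_j\|_{j,Q}+1/Q)^c.\label{m3}
\end{align}
For arbitrary $Y$ and periodic inputs, the same bounds hold in the limit $N\to\infty$.
\end{corollary}

\begin{proof}
For bounded inputs, \eqref{m1} is (K5), and \eqref{m2} restates Proposition \ref{inverse}. In general, truncate all inputs at height $B$. This changes them by at most $B^{1-p/p_0}$ in $L^{p_0}$, where $p_0=2^s+k+l+2$. That norm controls both seminorms and, by H\"older's inequality, the change in $\Gamma$. Rescaling the truncated inputs costs $B^{k+l+2}$. Take $p$ large, and take $B$ to be a small negative power of the bracket on the right.

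For \eqref{m3}, let $Q'$ be a small negative power of the bracket. Replace $w_Q$ by $w_{Q'}$ using \eqref{m1} and Lemma \ref{weight}. Then expand $w_{Q'}$ into linear phases and apply \eqref{m2}.
\end{proof}

\section{Verifying the sparse jump estimate}\label{verify}

We now prove Theorem \ref{sparse}. Constants may depend on $A$, and we may assume that $\lambda$ is small. As $A_t$ is bounded, we may discard any set of segments of weight $O(\lambda^c|I_0|)$. By (S2), this allows us to assume $u\ge\lambda^{-1/2}$ for all segments.

Call an error $\mathcal E_t(x)$ \emph{acceptable} if $\sum_{t,x}\mu_t(x)|\mathcal E_t(x)|\lesssim\lambda^c|I_0|$. We shall replace $A_u$ and $A_v$, up to acceptable errors, by averages to which Theorem \ref{linear} applies.

Let $Q=\lambda^{-C_2}$, and let $Q_t$ be the least number of the form $Q^{2^i}$, $i\geq0$, that is at least $t^{C_2}$. The constant $C_2$ is large in terms of $A$ and the exponents in Lemma \ref{weight} and Corollary \ref{minor}. Then choose $\rho$ so small that
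\[
Q^\rho\le\lambda^{-\kappa/100},\qquad Q_t^{3\rho}\le t^{1/4}\quad\text{for all }t\ge\lambda^{-1/2}.
\]
Put $\ell_{l+1}=\lceil Q^\rho\rceil$ and $\ell_j=C_3\ell_{j+1}$, with $C_3$ a large integer. Thus $\ell_j<\sqrt t$. At scale $t$, all trigonometric polynomials below have denominators and coefficient sums at most $\exp(O(t^{1/4}))$. In Steps 1--3 the grid defining $\Pi_{Q,r}$ is arbitrary, and $N=N_t$.

\subsection*{Step 1: passing to major arcs}

Let $A_t^{Q'}$ be $A_t$ with $w$ replaced by $w_{Q'}$ and each $g_j$ replaced by $\Pi_{Q',r_j}g_j$, where $r_j=d_jt-\lfloor\sqrt t\rfloor$.

On a grid interval of length $2^{r_j}$, the sum of $g_j-\Pi_{Q_t,r_j}g_j$ over any residue class of modulus at most $Q_t$ is $\exp(O(t^{1/4}))$. Splitting a progression along the grid gives $\|g_j-\Pi_{Q_t,r_j}g_j\|_{j,Q_t}\lesssim1/Q_t$. Replace the weight using \eqref{m1} and Lemma \ref{weight}, and then the functions using \eqref{m3} and Lemma \ref{project}. We obtain
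\[
\sum_{x\in I_0}|A_t(x)-A_t^{Q_t}(x)|\lesssim t^CQ_t^{-c}|I_0|\lesssim t^{-3}|I_0|.
\]
This is acceptable after summing over $t\ge\lambda^{-1/2}$.

\subsection*{Step 2: lowering the denominators}

We claim that for every interval $J$ of length $2^t$ and every $Q'=Q^{2^i}<Q_t$,
\begin{equation}\label{local}
\E_{x\in J}|A_t^{Q'^2}(x)-A_t^{Q'}(x)|\lesssim Q'^{-c}.
\end{equation}
Summing over $Q'$ and over $J\in\mathcal J$, and using (S3), then shows that $A_t^{Q_t}-A_t^Q$ is acceptable.

Split $J\times[N]$ into squares of side about $\sqrt N$. The values $x+P_j(n)$ pass $O(2^{\sqrt t})$ grid points. Each grid point is approached within $O(N^{d_j-1/2})$ by only $O(N^{1-1/(2d_j)})$ values of $n$. So on all but a proportion $O(N^{-c})$ of the squares, each projected function is a single trigonometric polynomial.

On such a square, the difference of the two kernels telescopes into $l+1$ terms
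\[
K(x,n)=\theta(n)\prod_jG_j(x+P_j(n)).
\]
Every factor is periodic, and each of its fixed moments is $O(\log^CQ')$. Either $\theta=w_{Q'^2}-w_{Q'}$, or $\theta=w_{Q'}$ and some $G_j$ has no frequency with denominator at most $Q'$.

Apply \eqref{box} with $L$ about $N^{1/4}$. By \eqref{periodic}, we may replace $\Box(K)$ by its mean, in which all variables run over $\Z/M\Z$ for a common period $M$. We show that this mean is $O(Q'^{-c})$.

Write $(x_0,n_0)$ for the base point in $\Box(K)$ and $(x,n)$ for the vertex $\omega=0$. Put $y=(h^0_1,\dots,h^0_k,n_0,h^1)$, and let $b_i$ be the $i$th coordinate vector in the group $Y$ of such tuples. The variables $x,n,y$ are independent and uniform. A vertex with $\omega_i=1$ does not involve $h_i^0$, and so is a function of $(x,y)+n(a_i,b_i)$, where $(a_0,b_0)=0$. The mean of $\Box(K)$ is therefore a limiting average $\Gamma(\theta)$, with nonlinear inputs $G_j$ and with linear inputs that are products of values of $K$. The periodic case of \eqref{m1} or \eqref{m3} bounds it by $O(Q'^{-c})$. This proves \eqref{local}.

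\subsection*{Step 3: coarsening the grids}

For $j=l,l-1,\dots,1$ in turn, we replace $\Pi_{Q,r_j}g_j$ by
\[
G^-_{j,t}=\Pi_{Q,d_jt-\ell_j}g_j.
\]
The error is the sum over $\ell_j\le\ell<\lfloor\sqrt t\rfloor$ of averages $\mathcal E_{t,\ell}$ whose $j$th nonlinear input is
\[
D_{t,\ell}=\Pi_{Q,d_jt-\ell-1}g_j-\Pi_{Q,d_jt-\ell}g_j.
\]
All inputs are now bounded by $2^{O(\ell_{l+1})}$. On each grid interval of length $2^{d_jt-\ell}$, the function $D_{t,\ell}$ is a trigonometric polynomial times a Haar function. Its sum over any residue class in that interval is therefore $2^{O(\ell_{l+1})}$. Hence $\|D_{t,\ell}\|_{j,2^{\ell/3}}\lesssim2^{-\ell/3}$.

Let $I$ have length $N^{d_j}$. For $x\in I$ and $j'>j$, the grid interval containing $x+P_{j'}(n)$ does not depend on $x$, except for a proportion $O(N^{-c})$ of the $n$. As $n$ varies it changes $O(2^{\ell_{j+1}})$ times. Expand the weight and the inputs with $j'>j$ into their frequencies. Then expand the periodic functions of $n$, and the cutoffs in $n$ smoothed at scale $2^{-\ell}N$, into linear phases. Applying \eqref{m2} to the family $P_1,\dots,P_j$ gives
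\[
\|\mathcal E_{t,\ell}\|_{L^1(I)}\lesssim2^{O(\ell_{j+1})}\ell\,2^{-c\ell}.
\]
For large $C_3$, the pointwise bound now gives $\|\mathcal E_{t,\ell}\|_{L^4(I)}\lesssim2^{-c\ell}$. On the other hand, Lemma \ref{improve} gives
\[
\|\mathcal E_{t,\ell}\|_{L^4(I)}^4\lesssim2^{O(\ell_{l+1})}\|D_{t,\ell}\|_{L^2(I^*)}^{2+\kappa}.
\]
A geometric mean of these two bounds is
\[
\|\mathcal E_{t,\ell}\|_{L^4(I)}^4\lesssim2^{-c\ell}\|D_{t,\ell}\|_{L^2(I^*)}^2.
\]
Summing over $I$ and $t$ with \eqref{square}, we find $\sum_{x\in I_0}\sup_t|\mathcal E_{t,\ell}(x)|\lesssim2^{-c\ell}|I_0|$. By (S1), the sum over $\ell\ge\ell_j$ is acceptable.

\subsection*{Step 4: using one kernel at both endpoints}

Put $G^+_{j,t}=\Pi_{Q,d_jt+\ell_j}g_j$. Let $I^+_{j,t}(x)$ be the grid interval of length $2^{d_jt+\ell_j}$ containing $x$, and let $G_{j,t,x}$ be the trigonometric polynomial that defines $G^+_{j,t}$ there. Let $B=\lambda^{-\eta}$ with $\eta>0$ small, and then let $p$ be a large even integer.

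We discard two sets of segments. First, translate the grid at random. For an endpoint $t$, the points $x+P_j(n)$, $n\in[N_t]$, all lie in $I^+_{j,t}(x)$ except with probability $O(2^{-\ell_j})$. Fix a translate for which the exceptional segments have weight $O(\lambda|I_0|)$, and discard them.

Second, discard the segments for which some $n\mapsto G^\pm_{j,t}(x+P_j(n))$ has $L^p[N_t]$ norm above $B$ at an endpoint $t$. By Lemma \ref{project}, Markov's inequality on each $J\in\mathcal J$, and (S3), their weight is $O(\lambda^{-A}B^{-p}\log^CQ\,|I_0|)=O(\lambda|I_0|)$.

By \eqref{periodic}, for the remaining segments $n\mapsto G_{j,v,x}(x+P_j(n))$ has $L^p$ norm at most $2B$ on every interval of length at least $2^{\lambda^{-1/2}}$. The same is true of $w_Q$. By H\"older's inequality, changing the $j$th input by $G$ in the next two replacements costs $O(B^l\,\mathrm H_{N_t}G(x))$.

\emph{From $G^-$ to $G^+$.} Put $D_t=G^-_{j,t}-G^+_{j,t}$. Partition $I_0$ into intervals $I$ of length $2^{d_jt}$, and let $\lambda_{t,I}=\E_{x\in I}\mu_t(x)\lesssim\lambda$. By (S1), $\sum_{t,I}|I|\lambda_{t,I}\le2|I_0|$. Put $\vartheta=(2+\kappa)/8$. H\"older's inequality and Lemmas \ref{project} and \ref{improve} give
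\begin{align*}
\sum_{t,x}\mu_t(x)\mathrm H_{N_t}D_t(x)
&\lesssim\log^CQ\sum_{t,I}|I|\,\lambda_{t,I}^{3/4}\|D_t\|_{L^2(I^*)}^{2\vartheta}\\
&\lesssim\lambda^{\kappa/8}\log^CQ\Big(\sum_{t,I}|I|\lambda_{t,I}\Big)^{1-\vartheta}\Big(\sum_{t,I}|I|\|D_t\|_{L^2(I^*)}^2\Big)^\vartheta\\
&\lesssim\lambda^{\kappa/8}\ell_j\log^CQ\,|I_0|.
\end{align*}
For small $\eta$, this is acceptable even after multiplication by $B^l$.

\emph{From $G_{j,u,x}$ to $G_{j,v,x}$.} For a trigonometric polynomial $G$ with frequencies in $\Sigma_Q$, let $\|G\|$ be the $\ell^2$ norm of its coefficients, and put $\mathrm HG=\lim_N\mathrm H_NG$. By \eqref{periodic}, we may use $\mathrm H$ in place of $\mathrm H_{N_u}$.

Write $G_I=\Pi_{Q,I}g_j$ for the grid intervals meeting $I_0$ with lengths between $2^{\lambda^{-1/2}}$ and $|I_0|$. If $G$ is a difference of two of these polynomials, then Lemma \ref{improve} and \eqref{periodic} give, on any such interval,
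\begin{equation}\label{fourth}
\E_{x\in I}(\mathrm HG(x))^4\lesssim\|G\|^{2+\kappa}\log^CQ.
\end{equation}

For each $r\geq 0$, form a family $\mathcal T_r$ by starting from the largest intervals and stopping whenever $G_I$ differs from its last stopped value by more than $2^{-r}$ in norm. Orthogonality of martingale increments gives $\sum_{I\in\mathcal T_r}|I|\lesssim4^r|I_0|$. Let $I^{(r)}$ be the smallest member of $\mathcal T_r$ containing $I$.

The pair $(I^{(r)},I^{(r+1)})$ is determined by its smaller member, and its two polynomials differ by $O(2^{-r})$ in norm. So \eqref{fourth} gives
\[
\sum_{x\in I_0}\sup_{I\ni x}\mathrm H(G_{I^{(r+1)}}-G_{I^{(r)}})(x)^4\lesssim2^{-r\kappa}\log^CQ\,|I_0|.
\]
Choose $r_0$ with $4^{r_0}$ comparable to $\lambda^{-1/2}$. Using H\"older's inequality and summing over $r\ge r_0$, we obtain
\[
\sum_{x\in I_0}\sup_{I\ni x}\mathrm H(G_I-G_{I^{(r_0)}})(x)\lesssim\lambda^{\kappa/16}\log^CQ\,|I_0|.
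\]
The replacement is therefore acceptable for the segments with $I^+_{j,u}(x)^{(r_0)}=I^+_{j,v}(x)^{(r_0)}$.

Any other segment lies over some $I\in\mathcal T_{r_0}$ and contains the scale $\lfloor(\log_2|I|-\ell_j)/d_j\rfloor$. By (S2), these segments have weight $O(\lambda4^{r_0}|I_0|)=O(\lambda^{1/2}|I_0|)$, and we discard them.

\subsection*{Step 5: applying the linear estimate}

Up to acceptable errors, $A_v(x)-A_u(x)$ is now
\[
\sum_n\psi_\s(n)F(x,n)\,w_Q(n)\prod_{j=1}^lG_{j,v,x}(x+P_j(n)).
\]
Truncate each of the last $l+1$ factors at height $B^2$, and let $K_\s$ be the product of the truncations divided by $B^{2l+2}$. Then $K_\s$ is $1$-bounded.

By the moment bounds in Step 4, if $p$ is large then truncation changes any product of at most $2^{k^2}(l+1)$ translates of these factors by $O(\lambda^2)$ in $L^1$, on any interval of length at least $2^{\lambda^{-1/2}}$. The untruncated products satisfy \eqref{periodic} with $L_0=\exp(O(Q^\rho))$. Hence the truncation error is acceptable, and \eqref{stable} holds.

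Theorem \ref{linear} bounds what remains by $O(B^{2l+2}\lambda^c\log(1/\lambda)|I_0|)$. For small $\eta$ this completes the proof of Theorem \ref{sparse}, and hence of Theorem \ref{main}.\qed

\section{Remarks}\label{remarks}

\subsection{The degree condition}

The condition $d_1>k$ is necessary for Proposition \ref{inverse}. Every polynomial in $(x,n)$ of degree at most $k$ is a sum of polynomials in the forms $x,x+a_1n,\dots,x+a_kn$. So if $\deg P\le k$, the linear iterates can cancel $e(\alpha(x+P(n)))$ for every real $\alpha$. Families such as $n,2n,n^2$ are therefore not covered. We also do not treat repeated degrees above one, or several commuting transformations.

\subsection{Quantitative aspects}

The exponent in Theorem \ref{main}(ii) is large. We do not obtain the $r$-variation bounds for all $r>2$, nor the endpoint H\"older exponents, that \cite{KMT,KMTT} prove for $k=l=1$. For $w=\Lambda$ the constants are ineffective, because the estimate quoted from \cite{Leng} relies on Siegel's theorem.

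\begin{thebibliography}{99}

\bibitem{Aldous} D. Aldous, \emph{Representations for partially exchangeable arrays of random variables}, J. Multivariate Anal. 11 (1981).

\bibitem{BL} V. Bergelson and A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).

\bibitem{B1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{B2} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).

\bibitem{BGS} B. Bychawski, B. G{\l}owacki and I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.

\bibitem{FK} J. Fornal and B. Krause, \emph{Double recurrence and almost sure convergence: primes and weighted theory}, arXiv:2603.22203.

\bibitem{FHK} N. Frantzikinakis, B. Host and B. Kra, \emph{The polynomial multidimensional Szemer\'edi theorem along shifted primes}, Israel J. Math. 194 (2013).

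\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), and its erratum.

\bibitem{HKLMY} R. Han, V. Kova\v c, M. Lacey, J. Madrid and F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. 26 (2020).

\bibitem{HK} B. Host and B. Kra, \emph{Convergence of polynomial ergodic averages}, Israel J. Math. 149 (2005).

\bibitem{IW} A. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006).

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J.~Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem{KMT} B. Krause, M. Mirek and T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).

\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.

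\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{Leibman} A. Leibman, \emph{Convergence of multiple ergodic averages along polynomials of several variables}, Israel J. Math. 146 (2005).

\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{MWW} M. Mirek, R. Wan and J. Wright, \emph{Pointwise convergence of polynomial multiple ergodic averages along the primes}, arXiv:2505.15549.

\bibitem{OAI} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem{Peluse} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020).

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, arXiv:1903.02592.

\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012).

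\bibitem{Ter} J. Ter\"av\"ainen, \emph{Pointwise convergence of ergodic averages with M\"obius weight}, arXiv:2401.03174.

\bibitem{Trojan} B. Trojan, \emph{Variational estimates for discrete operators modeled on multi-dimensional polynomial subsets of primes}, Math. Ann. 374 (2019).

\bibitem{Walsh} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\bibitem{WZ} T. Wooley and T. Ziegler, \emph{Multiple recurrence and convergence along the primes}, Amer. J. Math. 134 (2012).

\end{thebibliography}

\end{document}
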